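\documentclass[12pt]{article}

\usepackage{amsfonts,amsmath,amssymb}
\usepackage[english]{babel}

\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\hh}{\mathfrak h}
\newcommand{\nn}{\mathfrak n}
\newcommand{\st}[1]{\vskip 0.3cm {\bf #1}}
\newcommand{\pf}{\vskip 0.3cm {\sc Proof.} }
\newcommand{\sect}[1]{\bigskip\bigskip\centerline{\bf #1}\bigskip}

\begin{document}

\centerline{\bf Mappings with bounded distortion}
\centerline{\bf and cohomology of contact manifolds}
\vskip 0.5cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{ABSTRACT.}
\bigskip
{\small We consider closed contact manifolds which receive a nonconstant mapping with bounded distortion from the Heisenberg group $\HH^n$. We prove that the real cohomology algebra of such a manifold embeds into the cohomology algebra of the Heisenberg Lie algebra. This gives sharp bounds for the Betti numbers, independent of the distortion. We also show that the fundamental group is virtually abelian or virtually a lattice in $\HH^n$, and obtain a Liouville type theorem for mappings into the roto-translation group.}

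\sect{Introduction}

Let $M$ be a closed connected manifold of dimension $2n+1$, $n\geq 1$, with a contact form $\vartheta$ and a metric on the distribution $\xi=\ker\vartheta$. Darboux charts identify $M$ locally with the Heisenberg group $\HH=\HH^n$, so mappings with bounded distortion (quasiregular mappings) from $\HH$ to $M$ are defined. We call $M$ {\it $\HH$-elliptic} if some such mapping is nonconstant. We ask what this property implies for the topology of $M$.

The Riemannian version of the question has a long history. Suppose that a closed manifold $P$ receives a nonconstant quasiregular mapping from $\R^m$. Jormakka [14] classified such manifolds for $m=3$. By a theorem of Varopoulos [24], $\pi_1(P)$ has polynomial growth of degree at most $m$, and Manin and Prywes [16] proved that it is virtually abelian. Bonk and Heinonen [4] bounded the Betti numbers of $P$ in terms of $m$ and the distortion. Prywes [20] obtained the sharp bound $b_k\leq\binom mk$. Finally, Heikkil\"a and Pankka [11] proved that $H^*(P;\R)$ embeds into the exterior algebra of $\R^m$.

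The local theory on the Heisenberg group is well developed [7,\,12,\,25], but much less is known about $\HH$-ellipticity. F\"assler, Lukyanenko and Tyson [10] proved, for $n=1$, that the fundamental group of an $\HH$-elliptic manifold has growth of degree at most $4$. This criterion says nothing about simply connected manifolds, and it does not decide the case of the torus $T^3$. The universal cover of the standard contact torus is the roto-translation group. F\"assler, Koskela and Le Donne [9] showed that this group is not quasiconformally equivalent to $\HH^1$, which leaves non-injective mappings undecided. As far as we know, no bound for the cohomology of $\HH$-elliptic manifolds in intermediate degrees was available, not even one depending on the distortion.

In this paper we find the sharp form of the cohomological obstruction for contact manifolds of every dimension. Let $\hh$ be the Lie algebra of $\HH$ and $H^*(\hh)$ its cohomology algebra. The main results are the Liouville type theorem

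\st{Theorem~A.} If $M$ is $\HH$-elliptic, then there is an injective homomorphism of graded algebras $H^*(M;\R)\to H^*(\hh)$. In particular,
$$
b_k(M)=b_{2n+1-k}(M)\leq\binom{2n}{k}-\binom{2n}{k-2},\qquad 0\leq k\leq n,
$$
and the cup product $H^k\times H^l\to H^{k+l}$ vanishes whenever $k,l\leq n<k+l$.

\vskip 0.3cm

\noindent and the description of fundamental groups

\st{Theorem~B.} If $M$ is $\HH$-elliptic, then $\pi_1(M)$ has a subgroup of finite index which is either free abelian of rank at most $2n-1$ or isomorphic to a lattice in $\HH$.

\vskip 0.3cm

For Heisenberg nilmanifolds the embedding of Theorem~A is an isomorphism, so none of the bounds can be improved. The theorem shows that no contact structure on a torus is $\HH$-elliptic, and it produces simply connected manifolds with the same property.

Our starting point is the push-forward of functions. It goes back to Martio [17], and on Carnot groups it was developed by Ukhlov and Vodopyanov [23], who derived capacity inequalities and Liouville type theorems from it. Their estimate contains the maximal multiplicity of the mapping, which is unbounded in our problem. This factor disappears if one pushes forward the $\nu$-th power of a function and then takes the $\nu$-th root, where $\nu=2n+2$. A related estimate for averages of the counting function in $\R^m$ is due to Mattila and Rickman [18].

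\st{Theorem~C.} Let $N$ be a covering space of $M$, and let $f$ be a mapping with bounded distortion from a domain $\Omega\subset\HH$ to $N$. For a nonnegative $\eta\in C_0^\infty(\Omega)$ put
$$
w(y)=\Bigl(\sum_{x\in f^{-1}(y)}\eta(x)^\nu\Bigr)^{1/\nu}.
$$
Then $w$ has compact support, belongs to $L_\nu(N)$, and
$$
\|\nabla_H w\|_{\nu}\leq CK^{\frac{\nu-1}{\nu}}\|\nabla_H\eta\|_{\nu},
$$
where $K$ is the distortion coefficient of $f$ and $C$ depends only on $M$.

\vskip 0.3cm

Theorem~C controls the growth of $\pi_1(M)$, and it shows that $f$ covers $M$ evenly. After that we follow the rescaling scheme of [11,\,20]. The difficulty is that derivatives of $f$ in the vertical direction are not controlled, so the usual pull-back of forms is not available. We use the division of forms into low and high degrees introduced by Rumin [21]. This division is not compatible with the wedge product: the product of two forms of low degree can have high degree. That case has no Euclidean counterpart, and we treat it by a bilinear estimate (Lemma~4).

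We now fix the notation. Write $\hh=V\oplus\R T$, where $V$ has a basis $X_1,\dots,X_{2n}$ and the nontrivial brackets are $[X_i,X_{n+i}]=T$. The dual left-invariant forms are $\theta_1,\dots,\theta_{2n},\theta$, and $d\theta=-\sum_{i\leq n}\theta_i\wedge\theta_{n+i}$. The volume form on $\HH$ is $dx=\theta\wedge(d\theta)^n$. On $M$ it is $\vol=\vartheta\wedge(d\vartheta)^n$, and we scale $\vartheta$ so that $\int_M\vol=1$. Dilations are denoted by $\delta_t$, Carnot--Carath\'eodory balls by $B(x,r)$, and $B_r=B(0,r)$. A covering space $N$ of $M$ is taken connected and carries the lifted form and metric.

A continuous mapping $f:\Omega\to N$ has {\it bounded distortion} with coefficient $K$ if

1) $X_i(u\circ f)\in L_{\nu,\loc}(\Omega)$ for all $i$ and all $u\in C^\infty(N)$;

2) the horizontal differential $D_Hf(x):X_i\mapsto X_if(x)$ takes values in $\xi$ a.~e.;

3) $|D_Hf(x)|^\nu\leq KJ(x,f)$ a.~e.

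\noindent Here $J(x,f)=\lambda(x)^{n+1}$, where $\lambda$ is defined by $(D_Hf)^*d\vartheta=\lambda\,d\theta$. The existence of $\lambda$ follows from 1) and 2), see Lemma~1. In Darboux charts this is the usual definition. If a contact structure is not co-orientable, we call it $\HH$-elliptic when its co-orienting double cover is. Theorem~B and the embedding of Theorem~A descend from the double cover.

We use three known facts. The first is the change of variable formula [7,\,25]: for Borel functions $\varphi\geq0$,
\begin{equation}\label{area}
\int_\Omega\varphi(x)J(x,f)\,dx=\int_N\sum_{x\in f^{-1}(y)}\varphi(x)\,\vol(y).
\end{equation}
The second is the Poincar\'e inequality on Carnot--Carath\'eodory balls [13]. By chaining it gives $\|w-w_D\|_{L_\nu(D)}\leq C\|\nabla_Hw\|_{L_\nu(D')}$ if $D$ is open and relatively compact in a domain $D'\subset N$; here $w_D$ is the mean value. The third is the $\nu$-parabolicity of $\HH$: there are $\eta_j\in C_0^\infty(\HH)$ with
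\begin{equation}\label{par}
0\leq\eta_j\leq1,\qquad \eta_j=1\ \text{on}\ B_j,\qquad\|\nabla_H\eta_j\|_\nu\to0 .
\end{equation}

Put $\Lambda^k=\Lambda^kV^*$. Every form on $\HH$ can be written uniquely as $\omega=\omega_H+\theta\wedge\omega_T$, where $\omega_H$ and $\omega_T$ are functions with values in $\Lambda^*$. A form is {\it vertical} if $\omega_H=0$. A form on $N$ is vertical if it can be written as $\vartheta\wedge\sigma$. Multiplication by $d\theta$ maps $\Lambda^m$ to $\Lambda^{m+2}$ injectively for $m\leq n-1$ and surjectively for $m\geq n-1$. It follows that
$$
H^k(\hh)=\Lambda^k/(d\theta\wedge\Lambda^{k-2})\ \ (k\leq n),\qquad
H^k(\hh)=\{\theta\wedge e: e\in\Lambda^{k-1},\ d\theta\wedge e=0\}\ \ (k>n).
$$
The product of two classes of degrees $k,l\leq n<k+l$ is zero, because it is represented by a form $d\theta\wedge e=d(\theta\wedge e)$. The same linear algebra on $M$ shows that
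\begin{equation}\label{vert}
\deg\omega>n\quad\Longrightarrow\quad \omega-d(\vartheta\wedge\zeta)\ \text{is vertical for some smooth form}\ \zeta .
\end{equation}

For $\psi\in C_0^\infty(B_1)$, scalar or matrix-valued, define the averaging operator
$$
P_t^\psi u(x)=\int u(x\cdot\delta_tz)\psi(z)\,dz .
$$
It is bounded in $L_p$ uniformly in $t$, and $P^\psi_tu\to(\int\psi)u$ in $L_{p,\loc}$ as $t\to0$, for $p<\infty$. Integration by parts in $z$ gives
\begin{equation}\label{r1}
P_t^\psi(X_iu)=-t^{-1}P_t^{X_i\psi}u,\qquad\text{and}\quad \int X_i\psi=0 .
\end{equation}
We have $\Ad(z^{-1})X_i=X_i+\ell_i(z)T$, where $\ell_i$ is linear in the horizontal coordinates of $z$. Hence $X_iP_t^\psi u=P_t^\psi X_iu+tP_t^{\ell_i\psi}Tu$ and $TP_t^\psi u=P^\psi_tTu$. Writing $T=[X_1,X_{n+1}]$ and using \eqref{r1}, we obtain
\begin{equation}\label{r2}
X_iP_t^\psi u=\sum_jP_t^{\psi_{ij}}X_ju,\qquad
t\,TP_t^\psi u=\sum_jP_t^{\chi_j}X_ju .
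\end{equation}
The kernels here lie in $C_0^\infty(B_1)$, do not depend on $t$, and satisfy $\int\psi_{ij}=\delta_{ij}\int\psi$ and $\int\chi_j=0$.

For a $k$-form $\alpha$ on $N$, let $f_H^*\alpha=(D_Hf)^*\alpha$. This is a function with values in $\Lambda^k$. For a vertical $k$-form $\omega=\vartheta\wedge\sigma$, let $f^\#\omega=\lambda\,\theta\wedge f_H^*\sigma$. Then
\begin{equation}\label{size}
|f_H^*\alpha|\leq C(|\alpha|\circ f)|D_Hf|^k,\qquad
|f^\#\omega|\leq C(|\omega|\circ f)|D_Hf|^{k+1},
\end{equation}
and $f^\#\vol=J(x,f)\,dx$. The next lemma is a version for manifolds of results in [7,\,15]. We include its proof.

\st{Lemma~1.} Let $f:\Omega\to N$ be continuous and satisfy 1) and 2). Then $f_H^*d\vartheta=\lambda\,d\theta$ for some $\lambda\in L_{\nu/2,\loc}$. On every domain $D\Subset\Omega$ there are smooth mappings $f_\varepsilon:D\to N$ such that, as $\varepsilon\to0$,

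$1)$ $(f_\varepsilon^*\alpha)_H\to f_H^*\alpha$ in $L_{\nu/k}(D)$ for every smooth $k$-form $\alpha$;

$2)$ $f_\varepsilon^*\omega\to f^\#\omega$ in the sense of distributions for every smooth vertical form $\omega$.

\noindent In particular, $df^\#\omega=f^\#d\omega$ if both $\omega$ and $d\omega$ are vertical.

\pf Embed $N$ in a Euclidean space and let $\pi$ be a smooth retraction of a neighborhood onto $N$. Extend forms to this neighborhood by $\pi^*$. Fix $\varphi\in C_0^\infty(B_1)$ with $\int\varphi=1$, and put $F_\varepsilon=P_\varepsilon^\varphi f$ and $f_\varepsilon=\pi\circ F_\varepsilon$. Then $F_\varepsilon\to f$ uniformly on $D$. By \eqref{r2},
\begin{equation}\label{conv}
X_iF_\varepsilon\to X_if,\qquad \varepsilon\,TF_\varepsilon\to0\qquad\text{in}\ L_\nu(D).
\end{equation}
This proves assertion 1).

Let $g_\varepsilon(x)$ be the mean value of $|D_Hf|^2$ over $B(x,\varepsilon)$. The functions $g_\varepsilon$ are bounded in $L_{\nu/2}(D)$. Since $\vartheta_{f}(X_jf)=0$ a.~e., for every kernel $\psi$ we have
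$$
\bigl|\vartheta_{F_\varepsilon(x)}\bigl(P_\varepsilon^\psi X_jf(x)\bigr)\bigr|
\leq C\int|F_\varepsilon(x)-f(x\cdot\delta_\varepsilon z)|\,|X_jf(x\cdot\delta_\varepsilon z)|\,|\psi(z)|\,dz
\leq C\varepsilon g_\varepsilon(x),
$$
by the Cauchy--Schwarz and Poincar\'e inequalities. Write $f_\varepsilon^*\vartheta=a_\varepsilon+b_\varepsilon\theta$, where $a_\varepsilon$ is the horizontal part. By \eqref{r2}, both $a_\varepsilon/\varepsilon$ and $b_\varepsilon$ are bounded in $L_{\nu/2}(D)$. The horizontal part of the identity $df_\varepsilon^*\vartheta=f_\varepsilon^*d\vartheta$ is
$$
\sum_i\theta_i\wedge X_ia_\varepsilon+b_\varepsilon\,d\theta=(f_\varepsilon^*d\vartheta)_H .
$$
The first term tends to zero in the sense of distributions. Hence $f_H^*d\vartheta=\lambda\,d\theta$, and $b_\varepsilon\to\lambda$ weakly in $L_{\nu/2}(D)$.

Now let $\omega=\vartheta\wedge\sigma$ have degree $k$, and put $s=f_\varepsilon^*\sigma$. Then
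$$
f_\varepsilon^*\omega=b_\varepsilon\,\theta\wedge s_H+a_\varepsilon\wedge s_H+(a_\varepsilon/\varepsilon)\wedge\theta\wedge\varepsilon s_T .
$$
By \eqref{conv}, $s_H\to f_H^*\sigma$ and $\varepsilon s_T\to0$ in $L_{\nu/(k-1)}(D)$. Since $2+(k-1)\leq\nu$, the first term converges weakly to $f^\#\omega$, and the other two tend to zero in $L_1(D)$. The lemma is proved.

\sect{1.~Estimates of the push-forward function}

We begin with Theorem~C.

\st{Theorem~1.} Let $f:\Omega\to N$ have bounded distortion with coefficient $K$, and let $\eta$ and $w$ be as in Theorem~C. Then $w$ has compact support,
$$
\int_Nw^\nu\vol=\int_\Omega\eta^\nu J(x,f)\,dx,\qquad\text{and}\qquad
\|\nabla_H w\|_{\nu}\leq CK^{\frac{\nu-1}{\nu}}\|\nabla_H\eta\|_{\nu}.
$$

\pf The function $v=w^\nu$ is the push-forward of $\eta^\nu$. It vanishes outside the image of the support of $\eta$, and the equality is \eqref{area}.

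Let $Y$ be a smooth section of $\xi$. The $2n$-form $\omega=\iota_Y\vol$ is vertical, and $d\omega=(\dv Y)\vol$ is vertical too. By \eqref{area} and Lemma~1,
$$
\int_Nv\,\dv Y\vol=\int_\Omega\eta^\nu f^\#d\omega=-\nu\int_\Omega\eta^{\nu-1}d\eta\wedge f^\#\omega .
$$
Only the horizontal part of $d\eta$ enters the last integral. Put $\nu'=\nu/(\nu-1)$. Using \eqref{size}, the H\"older inequality, the distortion inequality and \eqref{area}, we get
$$
\Bigl|\int_Nv\,\dv Y\vol\Bigr|
\leq C\int_\Omega|\nabla_H\eta|\,\eta^{\nu-1}(|Y|\circ f)|D_Hf|^{\nu-1}dx
\leq C\|\nabla_H\eta\|_\nu\Bigl(K\int_N|Y|^{\nu'}v\vol\Bigr)^{1/\nu'} .
$$
By duality in $L_{\nu'}(v\vol)$, the distribution $\nabla_Hv$ equals $vh$, where $h$ is a measurable section of $\xi$ and
$$
\int_N|h|^\nu v\vol\leq C^\nu K^{\nu-1}\|\nabla_H\eta\|_\nu^\nu .
$$
In particular $\nabla_Hv\in L_1$. For $\varepsilon>0$ the chain rule gives $|\nabla_H(v+\varepsilon)^{1/\nu}|\leq v^{1/\nu}|h|$. We let $\varepsilon\to0$ and obtain the required estimate.

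\vskip 0.3cm

The first consequence is equidistribution.

\st{Corollary~1.} Let $f:\Omega\to M$ have bounded distortion with coefficient $K$. Let $\eta\in C_0^\infty(\Omega)$ be nonnegative, and put $A=\int\eta^\nu J(x,f)\,dx$. Then for every $h\in C(M)$
$$
\Bigl|\int_\Omega\eta^\nu(h\circ f)J(x,f)\,dx-A\int_Mh\vol\Bigr|\leq C(K,M)\|h\|_\infty A^{\frac{\nu-1}{\nu}}\|\nabla_H\eta\|_\nu .
$$

\pf By \eqref{area}, the left side is at most $\|h\|_\infty\|w^\nu-A\|_1$. The mean value $m$ of $w$ satisfies $m\leq\|w\|_\nu=A^{1/\nu}$. Therefore
$$
\|w^\nu-A\|_1\leq2\|w^\nu-m^\nu\|_1\leq CA^{\frac{\nu-1}{\nu}}\|w-m\|_\nu .
$$
It remains to apply the Poincar\'e inequality on $M$ and Theorem~1.

\vskip 0.3cm

The second consequence is the theorem of Varopoulos in our setting. For $n=1$ it is contained in [10].

\st{Corollary~2.} If $M$ is $\HH$-elliptic, then $\Gamma=\pi_1(M)$ is virtually nilpotent, and its degree of growth is at most $\nu$.

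\pf Lift a nonconstant mapping with bounded distortion to the universal cover $N$. Its Jacobian is not zero a.~e., since otherwise $D_Hf=0$ a.~e. Let $w_j$ be the functions which Theorem~1 associates with the sequence \eqref{par}. Then $\|\nabla_Hw_j\|_\nu\to0$. For large $j$ all $w_j$ dominate one fixed nonnegative function which is not zero a.~e. So there is a relatively compact domain $D\subset N$ such that the means of $w_j$ over $D$ stay above a positive constant.

Let $u_j(\gamma)$ be the mean of $w_j$ over $\gamma D$, and let $S$ be a finite generating set of $\Gamma$. The functions $u_j$ have finite support. Choose a relatively compact domain $D'$ containing the closures of $D$ and of all $sD$, $s\in S$. The translates of $D'$ have bounded overlap, so the Poincar\'e inequality gives
$$
E(u_j):=\sum_{\gamma\in\Gamma}\sum_{s\in S}|u_j(\gamma s)-u_j(\gamma)|^\nu\leq C\|\nabla_Hw_j\|_\nu^\nu\to0 .
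$$
Suppose that balls of radius $r$ in $\Gamma$ contain at least $cr^d$ elements for some $d>\nu$. Then the Sobolev inequality on $\Gamma$ [24, Chapter~VI] gives $\sup|u|^\nu\leq CE(u)$ for finitely supported $u$, a contradiction. By Gromov's theorem in the form of [8], a group which is not virtually nilpotent satisfies such a lower bound for every $d$. A virtually nilpotent group satisfies it when $d$ is its degree of growth. The corollary follows.

\sect{2.~Estimates for closed forms}

In this section $1\leq k\leq n$. We show that a closed $k$-form is controlled by its horizontal part. Lemmas~2 and~3 are close to the Poincar\'e lemma and the compensated compactness theorem for Rumin forms [2,\,3]. We give direct proofs in the form we need.

Let $\omega$ be a smooth closed $k$-form on $B_3$. The horizontal part of the equation $d\omega=0$ is $\sum_i\theta_i\wedge X_i\omega_H+d\theta\wedge\omega_T=0$. Multiplication by $d\theta$ is injective on $\Lambda^{k-1}$. Hence there are constant linear maps $A_i$ such that
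\begin{equation}\label{T}
\omega_T=\sum_iA_iX_i\omega_H .
\end{equation}

\st{Lemma~2.} There are matrix-valued kernels $\Psi_0,\dots,\Psi_3\in C_0^\infty(B_1)$, with $\int\Psi_0=\mathrm{Id}$ and $\int\Psi_3=0$, having the following property. For every smooth closed $k$-form $\omega$ on $B_3$ and every $0<t\leq1$,
$$
\omega=\omega_t-d\tau_t\quad\text{on}\ B_2,\qquad \tau_t=\int_0^t\sigma_s\,ds,
$$
where $\tau_t$ is smooth and
$$
\omega_t=P_t^{\Psi_0}\omega_H+t^{-1}\theta\wedge P_t^{\Psi_1}\omega_H,\qquad
\sigma_t=P_t^{\Psi_2}\omega_H+t^{-1}\theta\wedge P_t^{\Psi_3}\omega_H .
$$

\pf Let $R_z$ be the right translation by $z$, and let $\varphi$ be as in Lemma~1. For $z=\exp(z'+z''T)$ with $z'\in V$, let $Y_{t,z}$ be the left-invariant field $z'+2tz''T$. This is the velocity field of the family $t\mapsto R_{\delta_tz}$. Put
$$
\omega_t=\int R_{\delta_tz}^*\omega\ \varphi(z)\,dz,\qquad
\sigma_t=\int R_{\delta_tz}^*(\iota_{Y_{t,z}}\omega)\,\varphi(z)\,dz .
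$$
These forms are smooth in $(x,t)$ up to $t=0$. Cartan's formula gives $\partial_t\omega_t=d\sigma_t$, and so $\omega=\omega_t-d\tau_t$.

We have $R_{\delta_tz}^*\theta_i=\theta_i$ and $R_{\delta_tz}^*\theta=\theta+t\sum_i\ell_i(z)\theta_i$. Also
$$
\iota_{Y_{t,z}}\omega=\iota_{z'}\omega_H+2tz''\omega_T-\theta\wedge\iota_{z'}\omega_T .
$$
Therefore, with matrix-valued kernels $\psi_1,\dots,\psi_4$ independent of $t$,
$$
\omega_t=P_t^\varphi\omega_H+tP_t^{\psi_1}\omega_T+\theta\wedge P_t^\varphi\omega_T,\qquad
\sigma_t=P_t^{\psi_2}\omega_H+tP_t^{\psi_3}\omega_T+\theta\wedge P_t^{\psi_4}\omega_T .
$$
By \eqref{T} and \eqref{r1}, each expression $tP_t^\psi\omega_T$ equals $P_t^{\Psi}\omega_H$ for a kernel $\Psi$ with zero integral. The lemma follows.

\vskip 0.3cm

For $1<p<\infty$, let $Z^k_p$ be the closure in $L_p(B_3)$ of the horizontal parts of smooth closed $k$-forms. Let $p'=p/(p-1)$.

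\st{Lemma~3.} Let $a_j\in Z_p^k$ converge weakly to $a$ in $L_p(B_3)$. Let $\chi_j$ be vertical forms of degree $2n+1-k$, supported in a fixed compact subset of $B_2$, which converge weakly to $\chi$ in $L_{p'}$. Suppose that the forms $d\chi_j$ are vertical and bounded in $L_{p'}$. Then
$$
\int a_j\wedge\chi_j\to\int a\wedge\chi .
$$

\pf Let $\omega$ be smooth and closed. In the wedge product with a vertical form only the horizontal part of the other factor matters. Hence Lemma~2 gives
$$
\Bigl|\int(\omega_H-P_t^{\Psi_0}\omega_H)\wedge\chi_j\Bigr|
=\Bigl|\int(\tau_t)_H\wedge d\chi_j\Bigr|\leq Ct\|\omega_H\|_p\|d\chi_j\|_{p'} .
$$
By continuity the resulting estimate holds with $a_j$ in place of $\omega_H$. For fixed $t$, the functions $P_t^{\Psi_0}a_j$ converge to $P_t^{\Psi_0}a$ strongly in $L_p(B_2)$. Thus
$$
\varlimsup_{j\to\infty}\Bigl|\int a_j\wedge\chi_j-\int P_t^{\Psi_0}a\wedge\chi\Bigr|\leq Ct .
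$$
Since $P_t^{\Psi_0}a\to a$ in $L_p(B_2)$ as $t\to0$, the lemma is proved.

\vskip 0.3cm

In the next lemma the test form is arbitrary. The integrand therefore contains the components $\omega_T$ and $\omega'_T$, but the estimate does not.

\st{Lemma~4.} Let $\omega$ and $\omega'$ be smooth closed forms on $B_3$ of degrees $k,l\in[1,n]$. Let $\psi$ be a smooth form of degree $2n+1-k-l$ with compact support in $B_2$. Then
$$
\Bigl|\int\omega\wedge\omega'\wedge\psi\Bigr|\leq C_\psi\|\omega_H\|_{L_2(B_3)}\|\omega'_H\|_{L_2(B_3)} .
$$

\pf For a smooth form $\chi$ on $B_2$ put
$$
[\chi]=\|\chi_T\|_2+\|\chi_H\|_2+\sum_i\|X_i\chi_H\|_2,
$$
with norms taken over $B_2$. Suppose that $\chi$ has compact support and degree $2n+1-l$. We apply \eqref{T} to $\omega'$ and integrate by parts. This gives
$$
\Bigl|\int\omega'\wedge\chi\Bigr|\leq C\|\omega'_H\|_2[\chi].
$$
By Lemma~2 with $t=1$ and Stokes' theorem, the integral in the statement equals $\pm\int\omega'\wedge\chi$, where $\chi=\omega_1\wedge\psi\pm\tau_1\wedge d\psi$. Since $[\chi]\leq C_\psi([\omega_1]+[\tau_1])$, it is enough to bound $[\omega_1]$ and $[\tau_1]$ by $C\|\omega_H\|_2$.

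For $[\omega_1]$ and for $\|(\tau_1)_H\|_2$ this is immediate from Lemma~2. By Lemma~2, \eqref{r2} and \eqref{r1}, each of the remaining functions $(\tau_1)_T$ and $X_i(\tau_1)_H$ has the form
$$
\int_0^1P_t^\Psi\omega_H\,\frac{dt}{t},\qquad \Psi\in C_0^\infty(B_1),\quad\int\Psi=0 .
$$
For such a kernel the operators $(P_s^\Psi)^*P_t^\Psi$ and $P_s^\Psi(P_t^\Psi)^*$ have norm at most $C\min(s/t,t/s)$ in $L_2(\HH)$. By the Cotlar--Stein lemma [22], the operators $\int_\varepsilon^1P_t^\Psi\,dt/t$ are bounded in $L_2(\HH)$ uniformly in $\varepsilon$. We apply them to $\omega_H$, extended by zero outside $B_3$, and let $\varepsilon\to0$. The lemma is proved.

\sect{3.~Liouville type theorem}

We need a form of Rickman's lemma on doubling balls (compare [5]).

\st{Lemma~5.} There is a constant $C_0=C_0(n)$ with the following property. Let $m$ be a locally finite measure without atoms on $B(x,10r)$, and let $m(B(x,r))\geq A>0$. Then there is a ball $B(y,s)$ such that $B(y,4s)\subset B(x,10r)$ and
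$$
m(B(y,s))\geq A,\qquad m(B(y,3s))\leq C_0\,m(B(y,s)).
$$

\pf Choose $C_0$ so that every ball of radius $3s$ is covered by $C_0$ balls of radius $s/2$ with centers in it. Start with $B(x,r)$. If the current ball violates the doubling inequality, one of these smaller balls has larger measure, and we pass to it. All centers stay within distance $6r$ of $x$. If the process did not stop, the centers would converge to an atom of $m$.

\vskip 0.3cm

Theorem~A will follow from a local statement.

\st{Theorem~2.} Suppose that the graded algebra $H^*(M;\R)$ does not embed into $H^*(\hh)$. Then for every $K$ there is a constant $C(K,M)$ such that
$$
\int_{B(x,r)}J(z,f)\,dz\leq C(K,M)
$$
for every mapping $f:B(x,10r)\to M$ with bounded distortion and coefficient $K$.

\pf The cohomology algebra of a rational homology sphere embeds into $H^*(\hh)$. So $M$ has a nonzero class of intermediate degree. By Poincar\'e duality and \eqref{vert}, there are closed forms $\alpha_0$ and $\beta_0$ such that
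\begin{equation}\label{dual}
1\leq\deg\alpha_0\leq n,\qquad\beta_0\ \text{is vertical},\qquad\int_M\alpha_0\wedge\beta_0=1 .
\end{equation}

Assume that the assertion is false. We apply Lemma~5 to the measures $J\,dx$, and compose the mappings with translations and dilations. This gives mappings $f_j:B_4\to M$ with coefficient $K$ such that
$$
L_j^\nu:=\int_{B_1}J(x,f_j)\,dx\to\infty,\qquad\int_{B_3}|D_Hf_j|^\nu dx\leq KC_0L_j^\nu .
$$
From them we construct an embedding of $H^*(M;\R)$ into $H^*(\hh)$.

\vskip 0.2cm
{\sl Step 1. Limits of pull-backs.} Call a smooth $k$-form $\omega$ on $M$ {\it admissible} if $k\leq n$, or if $k>n$ and $\omega$ is vertical. By \eqref{vert}, every cohomology class has an admissible representative. For admissible $\omega$ put
$$
\phi_j(\omega)=L_j^{-k}(f_j)_H^*\omega\quad(k\leq n),\qquad
\phi_j(\omega)=L_j^{-k-1}f_j^\#\omega\quad(k>n).
$$
By \eqref{size}, these forms are bounded by $C\|\omega\|_\infty$ in $L_{\nu/k}(B_3)$ and $L_{\nu/(k+1)}(B_3)$ respectively. Using separability, we pass to a subsequence such that $\phi_j(\omega)$ has a weak limit $\phi(\omega)$ for every admissible $\omega$. In degree $2n+1$ the limit is taken in the sense of measures. From now on we consider the limits on $B_2$.

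The measure $\mu=\phi(\vol)$ satisfies $\mu(\overline B_1)\geq1$. Apply Corollary~1 to $f_j$ with a fixed $\eta$ and divide by $L_j^\nu$. The right side is then $O(L_j^{-1})$. The functions $\eta^\nu$ determine measures, so
\begin{equation}\label{top}
\phi(h\vol)=\Bigl(\int_Mh\vol\Bigr)\mu,\qquad h\in C^\infty(M).
\end{equation}

Let $\omega$ be closed and admissible, of degree $k\leq2n$. For a.~e. $x$, the value $\phi(\omega)(x)$ is a closed element of $\Lambda^k\hh^*$. For $k\leq n$ this holds because the value lies in $\Lambda^k$. For $k>n$, the forms $f_j^\#\omega$ are vertical and closed by Lemma~1, and the horizontal part of $d(\theta\wedge b)$ is $d\theta\wedge b$. Let $\Phi(\omega)(x)\in H^k(\hh)$ be the class of $\phi(\omega)(x)$. In degree $2n+1$ we put $\Phi=\phi$.

For $k\leq n$, the function $\Phi(\omega)$ is determined by the integrals $\int\phi(\omega)\wedge\psi$, where
\begin{equation}\label{test}
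\psi=u\,\theta\wedge e,\qquad u\in C_0^\infty(B_2),\quad e\in\Lambda^{2n-k},\quad d\theta\wedge e=0 .
\end{equation}
Indeed, these $e$ form the annihilator of $d\theta\wedge\Lambda^{k-2}$. For such $\psi$, both $\psi$ and $d\psi$ are vertical.

\vskip 0.2cm
{\sl Step 2. $\Phi$ vanishes on exact forms.} Let $\omega=d\beta$ be admissible, of degree $k$. For $k=2n+1$ the claim is \eqref{top}.

Let $k\leq n$, and let $\psi$ be as in \eqref{test}. We apply Stokes' theorem to the smooth mappings of Lemma~1 and pass to the limit:
$$
\int(f_j)_H^*\omega\wedge\psi=\pm\int(f_j)_H^*\beta\wedge d\psi=O(L_j^{k-1}).
$$

Let $k=n+1$, and let $\psi$ be any test $n$-form. Multiplication by $d\theta$ maps $\Lambda^{n-1}$ onto $\Lambda^{n+1}$. Hence we can add a vertical test form to $\psi$ so that $d\psi$ becomes vertical. This does not change the product with the vertical form $f_j^\#\omega$. By Lemma~1,
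$$
\int f_j^\#\omega\wedge\psi=\pm\int(f_j)_H^*\beta\wedge d\psi=O(L_j^{n}).
$$

Let $k>n+1$. By \eqref{vert} we may assume that $\beta$ is vertical. Then $f_j^\#\omega=df_j^\#\beta$, and $f_j^\#\beta=O(L_j^{k})$ in $L_1(B_3)$.

In each case the bound is of lower order than the normalizing factor, so $\Phi(\omega)=0$. Thus $\Phi$ is a linear map on $H^*(M;\R)$.

\vskip 0.2cm
{\sl Step 3. $\Phi$ is multiplicative.} Let $\alpha$ and $\beta$ be closed admissible forms of degrees $1\leq k\leq l$, with $k+l\leq2n+1$. Then $k\leq n$. Put $p=\nu/k$. By Lemma~1, $\phi_j(\alpha)\in Z_p^k$. There are three cases.

(a) $k+l\leq n$. Take $\psi$ as in \eqref{test} for the degree $k+l$, and put $\chi_j=\phi_j(\beta)\wedge\psi$. By Lemma~1, $d\chi_j=\pm\phi_j(\beta)\wedge d\psi$. Both forms are vertical, and both are bounded in $L_{p'}$, since $k+l\leq\nu$. We have $\phi_j(\alpha\wedge\beta)=\phi_j(\alpha)\wedge\phi_j(\beta)$, so Lemma~3 gives $\Phi([\alpha][\beta])=\Phi[\alpha]\,\Phi[\beta]$.

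(b) $l>n$. Now $\phi_j(\beta)$ is vertical and closed, and it is bounded in $L_{p'}$, since $k+l+1\leq\nu$. The form $\alpha\wedge\beta$ is admissible, and again $\phi_j(\alpha\wedge\beta)=\phi_j(\alpha)\wedge\phi_j(\beta)$. Lemma~3 applies to $\chi_j=\phi_j(\beta)\wedge\psi$ for every test form $\psi$ of degree $2n+1-k-l$. It gives $\phi(\alpha\wedge\beta)=\phi(\alpha)\wedge\phi(\beta)$.

(c) $l\leq n<k+l$. In this case $\Phi[\alpha]\,\Phi[\beta]=0$ in $H^*(\hh)$. By \eqref{vert}, the class $[\alpha][\beta]$ has a vertical representative $\rho=\alpha\wedge\beta-d(\vartheta\wedge\zeta)$. Let $f_{j,\varepsilon}$ be the smooth mappings given by Lemma~1 on $B_3$. For every test form $\psi$,
$$
\int f_j^\#\rho\wedge\psi=\lim_{\varepsilon\to0}\int f_{j,\varepsilon}^*\alpha\wedge f_{j,\varepsilon}^*\beta\wedge\psi
\ \pm\int f_j^\#(\vartheta\wedge\zeta)\wedge d\psi .
$$
The exponents $\nu/k$ and $\nu/l$ exceed $2$. Hence, by Lemmas~4 and~1, the limit is at most
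$$
C_\psi\|(f_j)_H^*\alpha\|_2\,\|(f_j)_H^*\beta\|_2=O(L_j^{k+l}).
$$
The last integral is also $O(L_j^{k+l})$ by \eqref{size}, because $\vartheta\wedge\zeta$ has degree $k+l-1$. The normalizing factor for $\rho$ is $L_j^{k+l+1}$. Therefore $\Phi([\alpha][\beta])=\phi(\rho)=0$, as required.

\vskip 0.2cm
{\sl Step 4. Evaluation at a point.} By \eqref{dual}, \eqref{top} and case (b),
$$
\mu=\phi(\alpha_0)\wedge\phi(\beta_0).
$$
So the nonzero measure $\mu$ has an integrable density, and $\Phi$ takes values in functions $B_2\to H^*(\hh)$ in all degrees. Fix a homogeneous basis of $H^*(M;\R)$. Step~3 gives finitely many identities for products of its elements, each valid a.~e. Choose a point $x$ at which they all hold and the density of $\mu$ is not zero. Then $c\mapsto\Phi(c)(x)$ is a homomorphism of graded algebras, and it is nonzero in the top degree. By Poincar\'e duality, every nonzero homogeneous class divides the top class. Hence this homomorphism is injective. This contradicts the hypothesis, and Theorem~2 is proved.

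\vskip 0.3cm

The next statement, together with the description of $H^*(\hh)$ in the introduction and Poincar\'e duality, is Theorem~A.

\st{Theorem~3.} Suppose that $H^*(M;\R)$ does not embed into $H^*(\hh)$. Then every mapping $f:\HH\to M$ with bounded distortion is constant.

\pf By Theorem~2, the number $A=\int_\HH J(x,f)\,dx$ is finite. Take $\alpha_0,\beta_0$ as in \eqref{dual}, and let $k=\deg\alpha_0$ and $p=\nu/k$. Corollary~1, applied with the functions \eqref{par}, gives
$$
\int_\HH f_H^*\alpha_0\wedge f^\#\beta_0=\int_\HH f^\#(\alpha_0\wedge\beta_0)=A .
$$
Put $f_j=f\circ\delta_j$, and fix $\eta\in C_0^\infty(B_2)$ equal to $1$ on $B_1$. Let $a_j=(f_j)_H^*\alpha_0$ and $\chi_j=\eta f_j^\#\beta_0$. By dominated convergence, $\int a_j\wedge\chi_j\to A$.

On the other hand, $\int|D_Hf_j|^\nu dx\leq KA$, and the integrals of $|D_Hf_j|^\nu$ over the complement of any neighborhood of the origin tend to zero. Hence $a_j\to0$ weakly in $L_p$ and $\chi_j\to0$ weakly in $L_{p'}$. The forms $d\chi_j=d\eta\wedge f_j^\#\beta_0$ are vertical and bounded in $L_{p'}$. Lemma~3 gives $A=0$. Thus $D_Hf=0$ a.~e., and $f$ is constant.

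\st{Remark~1.} Let $\Gamma\subset\HH$ be a lattice. The projection $\HH\to\Gamma\backslash\HH$ has bounded distortion, and $H^*(\Gamma\backslash\HH;\R)\cong H^*(\hh)$ by Nomizu's theorem [19]. So all bounds of Theorem~A are attained simultaneously.

\st{Corollary~3.} No contact structure on the torus $T^{2n+1}$ is $\HH^n$-elliptic. No contact structure on the connected sum of six or more copies of $S^2\times S^3$ is $\HH^2$-elliptic.

\pf Theorem~A gives $b_1\leq2n$, and it gives $b_2\leq5$ for $n=2$.

\vskip 0.3cm

Both families do carry contact structures; for tori see [6]. The manifolds of the second family are simply connected.

The roto-translation group is $\R^3$ with the contact form $\cos z\,dx+\sin z\,dy$ and a left-invariant metric on its kernel. It is $4$-parabolic, like $\HH^1$, so a comparison of capacities alone does not give the following result.

\st{Corollary~4.} Every mapping with bounded distortion from $\HH^1$ to the roto-translation group is constant.

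\pf The form and the metric descend to $\R^3/(2\pi\mathbb Z)^3$. We compose the mapping with the projection and apply Corollary~3.

\sect{4.~Fundamental groups of $\HH$-elliptic manifolds}

We now combine the two obstructions and prove Theorem~B.

\st{Theorem~4.} Let $M$ be $\HH$-elliptic. Then $M$ has a finite cover $M'$ such that one of the following holds:

$1)$ $\pi_1(M')\cong\mathbb Z^m$ with $m\leq2n-1$;

$2)$ $\pi_1(M')$ is isomorphic to a lattice in $\HH$, and $H^*(M';\R)\cong H^*(\hh)$.

\pf By Corollary~2 there is a finite cover $M'$ whose fundamental group $\Gamma$ is torsion-free and nilpotent. Then $\Gamma$ is a lattice in a simply connected nilpotent Lie group. Let $\nn$ be its Lie algebra and $\nn=\nn_1\supset\nn_2\supset\dots$ the lower central series. By the Bass--Guivarc'h formula for the degree of growth and Corollary~2,
\begin{equation}\label{bass}
\sum_i i\dim(\nn_i/\nn_{i+1})\leq2n+2 .
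\end{equation}

We have $H^*(\Gamma;\R)\cong H^*(\nn)$ by [19]. The classifying map of $M'$ induces an isomorphism $H^1(\nn)\to H^1(M';\R)$ and an injection $H^2(\nn)\to H^2(M';\R)$. Hence the kernel $E$ of the cup product $\Lambda^2H^1\to H^2$ is the same for $M'$ and for $\nn$. For $\nn$ we have $H^1(\nn)=(\nn/\nn_2)^*$, and $E$ is the image of $(\nn_2/\nn_3)^*$ under the injective map dual to the bracket.

Mappings of $\HH$ lift to $M'$, so $M'$ is $\HH$-elliptic. Theorem~3 gives an embedding $\Phi:H^*(M';\R)\to H^*(\hh)$. It identifies $H^1(M';\R)$ with a subspace $U\subset V^*$, and it identifies $E$ with $\Lambda^2U\cap\R\,d\theta$. The form $d\theta$ is nondegenerate, so it belongs to $\Lambda^2U$ only if $U=V^*$.

If $U\neq V^*$, then $E=0$. Hence $\nn_2=\nn_3$, and $\nn$ is abelian of dimension $\dim U\leq2n-1$. This is case 1).

If $U=V^*$, then $\dim(\nn/\nn_2)=2n$ and $\dim(\nn_2/\nn_3)=1$, and the bracket induces a nondegenerate form on $\nn/\nn_2$. Inequality \eqref{bass} forces $\nn_3=0$. Thus $\nn\cong\hh$. In degrees $k\leq n$ the algebra $H^*(\hh)$ is generated by $V^*$, so $\Phi$ is onto in these degrees. By Poincar\'e duality on both sides it is onto in all degrees. This is case 2), and the theorem is proved.

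\vskip 0.3cm

In dimension three we obtain an analogue of Jormakka's classification, up to two manifolds. Here contact structures need not be co-orientable.

\st{Corollary~5.} Let $M$ be a closed connected $3$-manifold other than $S^2\times S^1$ and $\R P^3\#\R P^3$. Then $M$ carries an $\HH^1$-elliptic contact structure if and only if $M$ is a spherical manifold or a Nil manifold.

\pf Let $M$ be $\HH^1$-elliptic. It is orientable, as is every contact $3$-manifold. By Theorem~4, $\pi_1(M)$ is finite, virtually $\mathbb Z$, or virtually a lattice in $\HH^1$. By geometrization [1], $M$ is then, respectively, spherical, one of the two excluded manifolds, or a Nil manifold.

Conversely, a spherical manifold is a quotient of $S^3$ by a finite subgroup of $U(2)$. It inherits the standard contact structure, and the Cayley transform $\HH^1\to S^3$ is conformal. A Nil manifold is a quotient of $\HH^1$ by a group of isometries, which preserve the horizontal distribution. In both cases the projection gives a nonconstant mapping with bounded distortion.

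\st{Remark~2.} Our obstructions do not apply to the two manifolds excluded in Corollary~5, and we do not decide their case here. We also do not claim a converse to Theorem~A.

\vskip 0.5cm

\centerline{REFERENCES}

\begin{enumerate}

\item
Aschenbrenner M., Friedl S., Wilton H. {\it 3-manifold groups} -- Z\"urich: European Mathematical Society. -- 2015.

\item
Baldi A., Franchi B., Pansu P. {\it Poincar\'e and Sobolev inequalities for differential forms in Heisenberg groups and contact manifolds}//
J. Inst. Math. Jussieu -- 2022. -- V.~21. -- P.~869--920.

\item
Baldi A., Franchi B., Tchou N., Tesi M.~C. {\it Compensated compactness for differential forms in Carnot groups and applications}//
Adv. Math. -- 2010. -- V.~223. -- P.~1555--1607.

\item
Bonk M., Heinonen J. {\it Quasiregular mappings and cohomology}//
Acta Math. -- 2001. -- V.~186. -- P.~219--238.

\item
Bonk M., Poggi-Corradini P. {\it The Rickman--Picard theorem}//
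Ann. Acad. Sci. Fenn. Math. -- 2019. -- V.~44. -- P.~615--633.

\item
Bourgeois F. {\it Odd dimensional tori are contact manifolds}//
Int. Math. Res. Not. -- 2002. -- N.~30. -- P.~1571--1574.

\item
Dairbekov N.~S. {\it Mappings with bounded distortion on Heisenberg groups}//
Siberian Math. J. -- 2000. -- V.~41. -- P.~465--486.

\item
van den Dries L., Wilkie A.~J. {\it Gromov's theorem on groups of polynomial growth and elementary logic}//
J. Algebra -- 1984. -- V.~89. -- P.~349--374.

\item
F\"assler K., Koskela P., Le Donne E. {\it Nonexistence of quasiconformal maps between certain metric measure spaces}//
Int. Math. Res. Not. -- 2015. -- N.~16. -- P.~6968--6987.

\item
F\"assler K., Lukyanenko A., Tyson J.~T. {\it Heisenberg quasiregular ellipticity}//
Rev. Mat. Iberoam. -- 2019. -- V.~35. -- P.~471--520.

\item
Heikkil\"a S., Pankka P. {\it De Rham algebras of closed quasiregularly elliptic manifolds are Euclidean}//
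Ann. of Math. -- 2025. -- V.~201. -- P.~459--488.

\item
Heinonen J., Holopainen I. {\it Quasiregular maps on Carnot groups}//
J. Geom. Anal. -- 1997. -- V.~7. -- P.~109--148.

\item
Jerison D. {\it The Poincar\'e inequality for vector fields satisfying H\"ormander's condition}//
Duke Math. J. -- 1986. -- V.~53. -- P.~503--523.

\item
Jormakka J. {\it The existence of quasiregular mappings from $\R^3$ to closed orientable 3-manifolds}//
Ann. Acad. Sci. Fenn. Ser. A I Math. Dissertationes -- 1988. -- V.~69.

\item
Kleiner B., M\"uller S., Xie X. {\it Sobolev mappings and the Rumin complex}//
arXiv preprint. -- 2021.

\item
Manin F., Prywes E. {\it On elliptic and quasiregularly elliptic manifolds}//
arXiv preprint. -- 2024.

\item
Martio O. {\it A capacity inequality for quasiregular mappings}//
Ann. Acad. Sci. Fenn. Ser. A I Math. -- 1970. -- V.~474. -- P.~1--18.

\item
Mattila P., Rickman S. {\it Averages of the counting function of a quasiregular mapping}//
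Acta Math. -- 1979. -- V.~143. -- P.~273--305.

\item
Nomizu K. {\it On the cohomology of compact homogeneous spaces of nilpotent Lie groups}//
Ann. of Math. -- 1954. -- V.~59. -- P.~531--538.

\item
Prywes E. {\it A bound on the cohomology of quasiregularly elliptic manifolds}//
Ann. of Math. -- 2019. -- V.~189. -- P.~863--883.

\item
Rumin M. {\it Formes diff\'erentielles sur les vari\'et\'es de contact}//
J. Differential Geom. -- 1994. -- V.~39. -- P.~281--330.

\item
Stein E.~M. {\it Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals} -- Princeton: Princeton Univ. Press. -- 1993.

\item
Ukhlov A., Vodopyanov S.~K. {\it Mappings with bounded $(P,Q)$-distortion on Carnot groups}//
Bull. Sci. Math. -- 2010. -- V.~134. -- P.~605--634.

\item
Varopoulos N.~Th., Saloff-Coste L., Coulhon T. {\it Analysis and geometry on groups} -- Cambridge: Cambridge Univ. Press. -- 1992.

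\item
Vodopyanov S.~K. {\it Foundations of the theory of mappings with bounded distortion on Carnot groups}//
Contemp. Math. -- 2007. -- V.~424. -- P.~303--344.

\end{enumerate}

\end{document}
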